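# A renormalization group trajectory for long-range percolation on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider percolation on $\mathbb Z$ with edge probabilities $1-\exp(-\beta|u-v|^{-1-\alpha})$ and $\alpha=1-\epsilon$ slightly below $1$. We construct an exact renormalization group map, a hyperbolic fixed point, and the trajectory leading to it from the critical lattice model. It follows that the susceptibility and the percolation probability obey power laws, whose exponents we compute to leading order in $\sqrt\epsilon$. It also follows that the critical connection functions have a universal, scale invariant limit.

AMS subject classification: 60K35; 82B43; 82B28; 37D10

## 1. Introduction

The renormalization group (RG) explains critical exponents by a picture taken from dynamical systems. A critical model is attracted by a hyperbolic fixed point, and the unstable eigenvalue there dictates what happens off criticality. For percolation, the resulting predictions have been confirmed in the mean-field regime and, by conformal methods, in the plane. In between, even the existence of the near-critical exponents is a long-standing problem.

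The simplest model with such an intermediate regime lives on $\mathbb Z$. Join two sites at distance $n$, independently for all pairs, with probability $1-e^{-\beta J(n)}$, where
$$J(n)=j(n)\,n^{-1-\alpha}.$$
The standard model is $j\equiv1$. To discuss universality, we allow any nonincreasing sequence $j$ equal to $1$ for large $n$. Let $\mathcal C$ be the cluster of the origin, $\theta(\beta)=\mathbb P(|\mathcal C|=\infty)$, $\chi(\beta)=\mathbb E|\mathcal C|$, and let $\beta_c$ be the percolation threshold. The exponent $\alpha$ plays the part of a dimension. The model is mean-field for $\alpha<\frac13$, has a discontinuous transition at $\alpha=1$ [3, 17], and has no transition for $\alpha>1$.

For $\frac13<\alpha<1$ the best results we know are Hutchcroft's [12, 13]. At $\beta_c$ the two-point function is of order $|u-v|^{\alpha-1}$, and $\mathbb P(|\mathcal C|\ge n)\asymp n^{-(1-\alpha)/(1+\alpha)}$. These exponents do not involve the unstable eigenvalue, whereas the exponent $\gamma$ of $\chi$ does. For $\gamma$, [13] proves scaling relations conditional on its existence, and [11] gives the upper bound $2\alpha/(1-\alpha)$. We prove existence and find the asymptotics as $\alpha\uparrow1$.

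**Main result**

**Theorem 1.1.** *There is a function $\nu$ of $\alpha=1-\epsilon$, defined for small $\epsilon>0$ and satisfying*
$$\frac1\nu=\frac{\sqrt{17}-1}{2\sqrt2}\,\sqrt\epsilon+O(\epsilon),$$
*with the following property. For every $j$ there is $\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$,*
$$\chi(\beta)\asymp(\beta_c-\beta)^{-\alpha\nu}\quad(\beta\uparrow\beta_c),\qquad \theta(\beta)\asymp(\beta-\beta_c)^{\epsilon\nu/2}\quad(\beta\downarrow\beta_c).$$
*The implied constants depend on $\alpha$ and $j$.*

**Theorem 1.2.** *In the same range, for every $n\ge2$ the measures*
$$\beta_c^{n/2}\,\ell^{-n(1+\alpha)/2}\sum_{u_1,\dots,u_n}\mathbb P_{\beta_c}(u_1,\dots,u_n\text{ are connected})\,\delta_{(u_1,\dots,u_n)/\ell}$$
*converge vaguely as $\ell\to\infty$. The limit is nonzero, independent of $j$, translation invariant, and homogeneous of degree $n(1+\alpha)/2$.*

Near $\alpha=1$, the large clusters at a given scale resemble a wire interrupted by rare cuts, or kinks. Let $y$ measure the density of kinks and $x$ the excess of the effective coupling over $1$. In suitable units one expects
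$$\dot x=\hat\epsilon-2y^2,\qquad \dot y=-xy-y^2,\tag{1.1}$$
with $\hat\epsilon$ proportional to $\epsilon$. Such heuristic equations go back to Anderson, Yuval and Hamann [4]. The term $\hat\epsilon$ is due to Kosterlitz [15], and (1.1) is the case $q=1$ of Cardy's equations for the Potts chain [7]. To our knowledge, neither theorem has been proved before for $\alpha$ near $1$. The usual expansion starts at the other end of the intermediate regime, as in [16] (heuristic) and [18] (rigorous, for spin models).

The fixed point of (1.1) lies at distance $O(\sqrt\epsilon)$ from the origin and is only weakly hyperbolic. The lattice model enters the picture at a distance independent of $\epsilon$, out of reach of the local stable manifold theorem. We bridge the gap with the idea by which Abdesselam [1] joined two fixed points of a $\phi^4$ theory. One solves for the deviation of the whole orbit from an approximate orbit, by a contraction in a space of sequences in the manner of Irwin [14]. The norm at each step is calibrated by the approximate coupling at that step.

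Our RG map acts on linear combinations of partitions. Its regulators and extraction step follow the pattern of [5, 6]. Section 9 shows that the lattice model reaches its domain, using arguments adapted from [2, 3, 8, 10]. The two sides of the transition are identified by comparison with critical models at neighbouring values of $\alpha$.

## 2. The general setting

We give each pair of sites at distance $n$ a Poisson number of edges, whose mean $\iota(n)$ is called the intensity. The Harris and BK inequalities and Mecke's formula are used freely. The letters $c,C$ denote positive constants that may change from line to line. We quote three results.

**(F1)** For $\alpha=1$ the threshold $\beta_1$ is finite, and $\theta_1=\theta(\beta_1)$ satisfies $\beta_1\theta_1^2\ge1$ [3, 17].

**(F2)** For finite $\Sigma\ni0$ let $\Gamma(\Sigma)=\sum_{u\in\Sigma,\,v\notin\Sigma}\mathbb P(0\leftrightarrow u\text{ in }\Sigma)\,\mathbb P(uv\text{ is open})$. If $\Gamma(\Sigma)<1$, the Simon–Lieb inequality gives
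$$\chi\le(1-\Gamma(\Sigma))^{-1}\sum_{u\in\Sigma}\mathbb P(0\leftrightarrow u\text{ in }\Sigma).$$
Such a set exists whenever $\beta<\beta_c$ [9].

**(F3)** For $\frac13<\alpha<1$ and integers $p\ge1$, $\mathbb E_{\beta_c}|\mathcal C\cap[-t,t]|^p\asymp t^{\alpha+(p-1)(1+\alpha)/2}$ [13]. This is used only for Theorem 1.2.

Since $J$ decreases with $\alpha$ and $\Gamma(\Sigma)$ is continuous in $\alpha$, (F2) shows that $\beta_c\to\beta_1$ as $\alpha\uparrow1$. Also, averaging over the integers $r\in[t,2t]$ produces an $r$ with
$$\Gamma([-r,r])\le\frac Ct\sum_{|u|\le2t}\mathbb P(0\leftrightarrow u\text{ in }[-2t,2t])\sum_n\min(n,t)\,\iota(n).\tag{2.1}$$

Fix a smooth nonincreasing function $\varpi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $1<N\le\infty$ set
$$\mathcal J_N(r)=\kappa\,r^{-2+\epsilon}\big(\varpi(r/N)-\varpi(r)\big).$$
A *model at scale $\ell$*, with normalization $\rho>0$ and couplings $(\epsilon,\kappa)$, is a translation invariant percolation with two independent families of edges. The *short* edges have length at most $2\ell$. The *long* edges have intensity $(\rho\ell)^{-2}\mathcal J_\infty(n/\ell)$, which increases with $\kappa$ and with $\epsilon$. For large integers $\ell$ the original model has this form, with short intensities $\beta J(n)\varpi(n/\ell)$ and
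$$\kappa=\beta\rho^2\ell^\epsilon.\tag{2.2}$$
For a partition $\pi$ of $\{1,\dots,n\}$ without singletons, put
$$Z(f_1,\dots,f_n)_\pi=(\rho\ell)^{-n}\sum_{u_1,\dots,u_n}\prod_if_i(u_i/\ell)\;\mathbb P(\text{the short edges induce }\pi\text{ on the }u_i).$$

## 3. Functional spaces

### 3.1 Activities

A *block* is an interval $[i,i+1)$ with $i\in\mathbb Z$. A *polymer* $X$ is a union of $|X|\ge1$ consecutive blocks. Its *anchor* is its middle block, the left one in case of a tie. Test functions are finite sums of Lipschitz functions on single blocks. On one block we use the norm $\|f\|=\max(\sup|f|,\operatorname{Lip}f)$.

A *diagram* with $n$ legs is a partition of $\{1,\dots,n\}\cup\{\mathsf l,\mathsf r\}$, where $\mathsf l,\mathsf r$ are two *terminals*. We form complex linear combinations of diagrams, with the $\ell^1$ norm, and **set to zero every diagram in which a leg is alone in its class**. The *mass* of a combination is the sum of its coefficients.

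An *activity* $F$ assigns to each list $\mathbf f=(f_1,\dots,f_n)$, $n\ge0$, a combination $F(\mathbf f)$ of diagrams with $n$ legs. It is multilinear and compatible with relabelling. We use only activities given by measures in the positions of the legs, and their limits in the norms below. We say that $F$ *lives on* $X$ if it depends only on the restrictions $f_i|_X$. It is *neutral* if $F(\emptyset)$ has mass zero.

Two diagrams are put in series by identifying the right terminal of the first with the left terminal of the second, and erasing it. The product $FF'$ is the series composition, summed over all ways of distributing the legs between the factors. Its unit $1$ joins the terminals and has no legs. The *cut* $\mathsf c$ separates them and has no legs.

For a measure $\mu$, the *wire* $I[\mu](\mathbf f)$ is $\prod_i\mu(f_i)$ times the diagram with a single class. We write $I(X)$ when $\mu$ is Lebesgue measure on $X$. The *kink* at $z\in X$ is
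$$Q_z(X)=I(X\cap(-\infty,z))\,(\mathsf c-1)\,I(X\cap[z,\infty)).$$

For nonnegative weights $\phi=(\phi_B)$ on blocks, let
$$|F|(\phi)=\sum_{n\ge0}\frac1{n!}\sum_{B_1,\dots,B_n}\phi_{B_1}\cdots\phi_{B_n}\sup\|F(f_1,\dots,f_n)\|,$$
where $f_i$ ranges over the unit ball of the block $B_i$. Then $|FF'|\le|F||F'|$ and $|I(X)|\le\exp\sum_{B\subset X}\phi_B$.

### 3.2 Adding edges

Given a kernel $\mathcal J$, define $\mathcal DF$ as follows. Append two legs and test them against $\frac12\mathcal J(|u-v|)$. Then take the difference of two operations: merging their classes and erasing them, minus simply erasing them.

This difference kills a diagram in which the two legs share a class, or in which one of them is alone. It is therefore compatible with our convention. The operators $\mathcal D$ commute, and $e^{\mathcal D}$ preserves the mass of $F(\emptyset)$. Adding a Poisson process of edges of finite total intensity acts on connection functions as $e^{\mathcal D}$. This is the expansion of a Poisson average in iterated differences.

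**Lemma 3.1.** *There are $c_1>0$ and a random nonnegative field $\zeta$ such that, for complex $|\kappa|\le2$ and $|\epsilon|\le\frac14$, and for $\mathcal J_N$ restricted to any set of pairs of blocks,*
$$|e^{\mathcal D}F|(\phi)\le\mathbb E|F|(\phi+\zeta),\qquad\mathbb E\exp\Big(4c_1\sum_{B\subset X}\zeta_B^2\Big)\le e^{C|X|}.$$

*Proof.* On the blocks of indices $i,i'$, the kernel and its derivatives are $O((1+|i-i'|)^{-3/2})$, uniformly in $N$. A smooth periodic extension and a Fourier expansion write it as $\sum_af_a\otimes g_a$ with
$$2\sum_a\|f_a\|\|g_a\|\le\mathsf C_{ii'}:=C(1+|i-i'|)^{-3/2}.$$
The matrix $\mathsf C$ is bounded on $\ell^2$, and positive definite by Pólya's criterion. Let $\zeta$ be the absolute value of a Gaussian field with this covariance.

The term $\mathcal D^m/m!$ is bounded by a sum over $2m$ extra legs with weight $(2^mm!)^{-1}\prod\mathsf C$. By Wick's theorem, the symmetrization of this weight is at most $\mathbb E\prod\zeta/(2m)!$. Summing over $m$ gives the first bound. The second follows, for small $c_1$, from the Gaussian determinant formula. ∎

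For $F$ living on $X$, put $\|F\|=\sup_\phi|F|(\phi)\exp(-c_1\sum_{B\subset X}\phi_B^2)$. Let $\mathcal B$ be the Banach space of families $K=(K(X))$ of neutral activities living on $X$, invariant under integer translations, with norm
$$\|K\|=\sum_{X\text{ anchored at }[0,1)}e^{A|X|}\|K(X)\|.$$
Here $A$ is a large absolute constant. Let $Q\in\mathcal B$ be given by $Q(X)=\int Q_z(X)\,dz$ for $|X|=7$, with $z$ running over the anchor, and by $Q(X)=0$ otherwise.

Given $\mathbf f$, choose a polymer $H$ containing the supports. Define $Z[K](\mathbf f)$ as a sum over collections of disjoint polymers meeting $H$. Each term is the product, from left to right, of the $K(X)$ and of $I$ on the remaining blocks, with the outer terminals erased. By neutrality the result does not depend on $H$. It is a continuous polynomial in $K$. We say that $(\kappa,K)$ *represents* a model if $Z=Z[K]$.

### 3.3 One defect on a wire

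Place an activity $F$ living on $X$ inside a long wire, and add edges with kernel $\mathcal J_N$.

- Edges with both ends on the same side of $X$ drop out.
- Edges passing over $X$ contribute $e^{b(G-1)}$, where $G$ joins the two terminals and $b=\int\mathcal J_N(r)(r-|X|)_+\,dr$.
- Edges with an end in $X$ turn $F$ into an activity $F_N^\flat$ living on $X$.

Since $G^2=G$,
$$e^{\mathcal D}(IFI)=I\,F_N\,I,\qquad F_N=GF_N^\flat+e^{-b}(1-G)F_N^\flat.\tag{3.1}$$
An edge with only one end in $X$ acts as a single leg, whose test function has bounded norm on each block. By Lemma 3.1,
$$|F_N^\flat|(\phi)\le\mathbb E|F|(\phi+\zeta+C)\le\exp\Big(C|X|+2c_1\sum\phi_B^2\Big)\|F\|,\tag{3.2}$$
and $F_N^\flat$ converges to $F^\flat_\infty$.

Now take $(\epsilon,\kappa)=(0,1)$. Then $\int r\mathcal J_N=\log N$, so $Ne^{-b}$ increases to $e^{\omega(|X|)}$, where
$$\omega(t)=\int\mathcal J_\infty(r)\min(r,t)\,dr=\log(c_0t)\qquad(t\ge2)$$
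for a constant $c_0>0$. For neutral $F$ define
$$\Phi(F)=\lim_{N\to\infty}N\cdot\big(\text{coefficient of }\mathsf c\text{ in }F_N(\emptyset)\big),\qquad\Psi(F)=\text{mass of }F_\infty^\flat(1_X).$$
Both are at most $e^{C|X|}\|F\|$ in modulus, and neither changes when $F$ is extended by wire. Summing over the polymers with a given anchor, we get bounded functionals on $\mathcal B$ with $\Phi(Q)=1$ and $\Psi(Q)=0$.

## 4. The algebraic definition of the RG map

Fix a large integer $L$ and call the intervals $[Li,Li+L)$ *new blocks*. The *halo* $X^*$ of a polymer consists of the new block containing its anchor, together with $2+\lceil|X|/L\rceil$ new blocks on each side. It contains the $2L$-neighbourhood of $X$, and has at most $7+2|X|/L$ new blocks. The map $(\kappa,K)\mapsto(\kappa',K')$ has three stages.

**Extraction.** Let $\vartheta=1+\Psi(K)$, and let $I_\vartheta$ be the wire of density $\vartheta$. Put $\tilde K(X)=K(X)+1_{|X|=1}(I(X)-I_\vartheta(X))$.

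**Reblocking and integration.** Let $Y$ be a union of consecutive new blocks. Consider the nonempty collections of disjoint polymers whose halos have union $Y$ and are connected through shared new blocks. For each collection take the ordered product of the $\tilde K(X)$ and of $I_\vartheta$ on the rest of $Y$. Sum these products and apply $e^{\mathcal D}$ with kernel $\mathcal J_L$. Call the result $K^\sharp(Y)$.

**Rescaling.** Put
$$K'(Y/L)(\mathbf f)=(\vartheta L)^{-n}K^\sharp(Y)\big(f_1(\cdot/L),\dots,f_n(\cdot/L)\big),\qquad\kappa'=L^\epsilon\vartheta^2\kappa.$$

**Lemma 4.1.** *Suppose that $(\kappa,K)$ represents a model at scale $\ell$ and lies in the domain of Theorem 5.1. Declare short the edges coming from $\mathcal J_L$. Then $(\kappa',K')$ represents the same model at scale $L\ell$, with normalization $\rho'=\vartheta\rho$.*

*Proof.* Writing $I=I_\vartheta+(I-I_\vartheta)$ on each uncovered block expresses $Z[K]$ through $\tilde K$ and $I_\vartheta$. Add the $\mathcal J_L$ edges inside a large interval.

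In a given term, an edge contributes zero unless a polymer lies at or between its ends, since otherwise both legs are on one stretch of wire. A contributing edge therefore lies in a halo. So the term factorizes over the connected groups of halos, and resummation gives $K^\sharp$.

Near the ends of the large interval the resummed activities are modified. They remain neutral and obey the bound of Step 1 below. Hence only those meeting $H$ contribute, and we may let the interval grow. Rescaling turns $I_\vartheta$ into $I$, and the remaining long edges into those with coupling $\kappa'$. ∎

## 5. The estimates on a single RG step

Let $s=\log L$ and $\hat\epsilon=s^2\epsilon$. Near $(\kappa,K)=(1,0)$ we use the coordinates $\xi=(x,y,R)$ given by
$$x=s\big(\kappa(1+\Psi(K))^2-1\big),\qquad y=\frac s{c_0}\Phi(K),\qquad R=K-\Phi(K)Q\in\ker\Phi.$$

**Theorem 5.1.** *For every sufficiently large $L$, the RG map is analytic near $(\epsilon,\xi)=0$, preserves reality, and has the form*
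$$x'=x+\hat\epsilon-2y^2+\mathcal E_1,\qquad y'=y-xy-y^2+\mathcal E_2,\qquad R'=\mathcal MR+\mathcal E_3,$$
*where $\mathcal M$ is linear and $\|\mathcal M\|\le\frac14$. With $t=|\epsilon|+|x|+|y|+\|R\|$, and constants depending on $L$,*
$$|\mathcal E_1|+|\mathcal E_2|\le Ct(\|R\|+|\epsilon|)+C|y|(|x|^2+|y|^2),\qquad\|\mathcal E_3\|\le C|y|^2+Ct\|R\|.$$

*Proof.* In Steps 1 and 2, $C$ does not depend on $A$ or $L$.

**Step 1: boundedness.** We have $\|\tilde K\|\le C_A\|K\|$, and we may assume $|\vartheta-1|\le\frac12$. A weight $\phi'$ on a new block induces weights at most $2\phi'/L$ on its old blocks. Let $|Y|$ count new blocks. Lemma 3.1 gives
$$\|K'(Y/L)\|\le e^{CL|Y|}\sum\prod\|\tilde K(X)\|,$$
summed over the collections of Section 4. Indeed, the regulators and the wire cost at most $\exp(8c_1L^{-1}\sum\phi'^2+4\sum\phi')$, which the new regulator absorbs. The terms in $\zeta$ cost $e^{CL|Y|}$.

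Now $|Y|\le\sum(7+2|X|/L)$. If $A\ge2C+2$ and $L\ge A+2$, it follows that $e^{(A+CL+2)|Y|}\le\prod C_Le^{A|X|}$. Dropping the constraints on the collection, we get
$$e^{A|Y|}\|K'(Y/L)\|\le e^{-2|Y|}\big(e^{C_L\|K\||Y|}-1\big).$$
So the series converge uniformly for small $\|K\|$, and the map is analytic.

**Step 2: the linear part at $(\epsilon,\kappa)=(0,1)$.** Let $\dot I\in\mathcal B$ be $\partial_\vartheta I_\vartheta|_{\vartheta=1}$ on single blocks. Then $\Phi(\dot I)=0$ and $\Psi(\dot I)=1$. The derivative $\mathcal LK$ of $K'$ consists of the terms with one polymer, with $\vartheta=1$ and with $\tilde K$ replaced by $K_1=K-\Psi(K)\dot I$. Note that $\Psi(K_1)=0$.

The kernel $\mathcal J_{LN}$ is the sum of $\mathcal J_L$ and a rescaled $\mathcal J_N$. So integration and rescaling divide $\Phi(F)$ and $\Psi(F)$ by $L$. Each new block anchors $L$ translates of a polymer, whence
$$\Phi(\mathcal LK)=\Phi(K),\qquad\Psi(\mathcal LK)=0.\tag{5.1}$$

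Take $F=K_1(X)$ with $|X|\le L$, and let $O(\cdot)$ hide a factor $e^{C|X|}\|F\|$. Let $a$ be the coefficient of $\mathsf c$ in $F_L(\emptyset)$. By (3.1), $a=O(L^{-1})$. Compare $F_L$ with
$$a\int Q_z(X)\,dz+\Psi(F)\,\dot I_X,\tag{5.2}$$
where $z$ runs over the anchor, and $\dot I_X$ is the wire on $X$ differentiated with respect to its density in the anchor. The legs are tested with functions $L^{-1}f(\cdot/L)$.

- *No legs.* The two sides agree, by neutrality.
- *One leg.* The kink term and the second term in (3.1) are $O(L^{-2})$. The first term in (3.1) is the mass of $F_L^\flat$ times the one-class diagram. Replacing $F^\flat_L$ by $F^\flat_\infty$ costs $O(L^{-2})$, since the extra edges carry test functions of norm at most $C/L$. If $X$ lies in one new block, replacing $f$ by its mean over the anchor costs $O(L^{-2})$, and we obtain the last term of (5.2). Otherwise the cost is $O(L^{-1})$, and this happens for at most $|X|$ of the $L$ translates.
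- *Two or more legs.* Put $\tau=L/(1+\max\phi')$. If $\tau\ge1$, this part is at most $\tau^{-2}$ times its value at the weights $\tau\phi'/L\le1$. If $\tau<1$, use (3.2) directly. In both cases it is $O(L^{-2})(1+\max\phi')^2\exp(2c_1L^{-1}\sum\phi'^2)$.

The halo has seven blocks, so the new regulator absorbs the dependence on $\phi'$. Summed over the translates, the errors are $O(L^{-1})$. The kink terms add up to a multiple of $Q$. The $\dot I_X$ terms, summed over $X$ as well, have coefficient $\sum_{|X|\le L}\Psi(K_1(X))=-\sum_{|X|>L}\Psi(K_1(X))$.

That sum, and the contribution of all $|X|>L$, are exponentially small in $L$. This follows from (3.2), because the old weight $e^{A|X|}$ exceeds the new weight $e^{A(7+2|X|/L)}$ by an exponentially large factor. Thus
$$\|\mathcal LK-\Phi(\mathcal LK)Q\|\le C_AL^{-1}\|K\|.$$
We take $\mathcal M$ to be the restriction of $\mathcal L$ to $\ker\Phi$.

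**Step 3: one kink.** Let $K=\eta Q$, so that $\vartheta=1$. A kink survives only if no edge passes over it. For all $(\epsilon,\kappa)$, the linear term of $K'$ is therefore exactly
$$L\exp\Big(-\int r\mathcal J_L\Big)\eta Q=e^{-x+O(\epsilon)}\eta Q.$$

**Step 4: two kinks at $(\epsilon,\kappa)=(0,1)$.** Let $F$ be the wire with factors $\mathsf c-1$ at $z$ and at $z+r$, where $r\ge2$.

Consider the three pieces of wire. By inclusion–exclusion, the coefficient of $\mathsf c$ in $F_N(\emptyset)$ is minus the probability that no edge joins two different pieces. The edges over $z$ have total intensity $\log N$. Those from the middle piece to the right one have intensity tending to $\omega(r)$. Hence $\Phi(F)=-1/(c_0r)$.

A single leg contributes to $\Psi(F)$ only when it lies on the middle piece and that piece is isolated. Hence $\Psi(F)=-re^{-2\omega(r)}=-1/(c_0^2r)$.

For $z\in[0,L)$, the two polymers are disjoint and have overlapping halos exactly when $\lfloor z\rfloor+7\le z+r<7L$. Over this region,
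$$\iint\frac{dz\,dr}r=\int_0^L\big(\log(7L-z)-\log(7+\lfloor z\rfloor-z)\big)\,dz=Ls.$$
Dividing by $L$ as in Step 2, the terms of order $\eta^2$ in $\Phi(K')$ and $\Psi(K')$ are $-s\eta^2/c_0$ and $-s\eta^2/c_0^2$.

Finally, $x'=s\big(L^\epsilon(1+x/s)(1+\Psi(K'))^2-1\big)$, and $K'=0$ when $K=0$. Taylor's formula, together with (5.1) and Steps 3 and 4, gives the theorem. ∎

## 6. Elementary estimates on the approximate sequence

Let $\epsilon>0$ and $y_*=\sqrt{\hat\epsilon/2}$.

**Lemma 6.1.** *For each $\bar y_0\ge y_*$, (1.1) has a solution $(\bar x,\bar y)$ that starts at height $\bar y_0$, converges to $(-y_*,y_*)$, and has $p:=1+\bar x/\bar y\in[0,2]$ at all times. Moreover $p(0)\to2$ as $y_*/\bar y_0\to0$.*

*Proof.* Put $w=(y_*/y)^2$ and use the time $\int y\,dt$. The equations become
$$p'=(p-2)(p+1)+2w,\qquad w'=2pw.$$
The point $(0,1)$ is a saddle. One branch of its stable curve lies in the rectangle $[0,2]\times[0,1]$, which is invariant in backward time. Along this branch $w$ is monotone, so it is constant on the backward limit set. That set can only be the point $(2,0)$. ∎

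Sample this solution at integer times. The sequence $\bar y_n$ is our *calibrator*. It is nonincreasing, $\hat\epsilon\le2\bar y_n^2$, and
$$\bar x_{n+1}=\bar x_n+\hat\epsilon-2\bar y_n^2+O(\bar y_n^3),\qquad\bar y_{n+1}=\bar y_n(1-p_n\bar y_n)+O(\bar y_n^3).$$
With $\delta x_n=x_n-\bar x_n$ and $\delta y_n=y_n-\bar y_n$, define
$$U_n=\frac{\delta x_n-\delta y_n}{\bar y_n},\qquad V_n=\frac{\delta x_n+4\delta y_n}{\bar y_n},\qquad W_n=\frac{R_n}{\bar y_n^{3/2}}.$$

Let $\sigma>0$ be small and assume $\bar y_0\le\sigma^4$. We run the RG at a parameter $\epsilon'$ with $|\epsilon'-\epsilon|\le\sigma^2\epsilon$. Put $q_n=2-p_n$, $a_n=3-\frac45q_n$ and $b_n=2+\frac15q_n$. Theorem 5.1 becomes
$$\begin{aligned}U_{n+1}&=(1+a_n\bar y_n)U_n+\bar y_n\big(-\tfrac15q_nV_n+\mathcal N_{1,n}\big),\\V_{n+1}&=(1-b_n\bar y_n)V_n+\bar y_n\big(-\tfrac45q_nU_n+\mathcal N_{2,n}\big),\\W_{n+1}&=\mathcal M_nW_n+\mathcal N_{3,n},\qquad\|\mathcal M_n\|\le\tfrac13.\end{aligned}\tag{6.1}$$
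The $\mathcal N_{i,n}$ are analytic and bounded by $C(\sigma^2+\bar y_0^{1/2})\le C\sigma^2$ on the complex polydisc $|U_n|,|V_n|,\|W_n\|\le\sigma$. By Cauchy's estimate they are $C\sigma$-Lipschitz on the polydisc of half that radius. The reason for these coordinates is that
$$\frac{q_n}{5a_n}\le\frac27,\qquad\frac{4q_n}{5b_n}\le\frac23,\tag{6.2}$$
uniformly along the whole crossover and in $\epsilon$.

## 7. Fixed point in the space of sequences

We give sequences $(U_n,V_n,W_n)_{n\ge0}$ the supremum norm.

**Theorem 7.1.** *Let $\sigma$ be small enough and $|V_0|,\|W_0\|\le\sigma/10$. There is exactly one value $U_0=g(\epsilon',V_0,W_0)$ for which the solution of (6.1) has norm at most $\sigma/2$. Its norm is then at most $\max(|V_0|,\|W_0\|)+C\sigma^2$. The function $g$ is analytic, $\frac13$-Lipschitz in $(V_0,W_0)$, and $g(\epsilon',0,0)=O(\sigma^2)$.*

*Proof.* We solve for $U$ from the future and for $V,W$ from the past. Bounded solutions of (6.1) are exactly the fixed points of the map on sequences given by the right-hand sides of
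$$\begin{aligned}U_n&=-\sum_{k\ge n}\ \prod_{n\le i\le k}(1+a_i\bar y_i)^{-1}\,\bar y_k\big(-\tfrac15q_kV_k+\mathcal N_{1,k}\big),\\V_n&=\prod_{i<n}(1-b_i\bar y_i)V_0+\sum_{k<n}\ \prod_{k<i<n}(1-b_i\bar y_i)\,\bar y_k\big(-\tfrac45q_kU_k+\mathcal N_{2,k}\big),\\W_n&=\mathcal M_{n-1}\cdots\mathcal M_0W_0+\sum_{k<n}\mathcal M_{n-1}\cdots\mathcal M_{k+1}\mathcal N_{3,k}.\end{aligned}$$
Two sums telescope:
$$\sum_{k\ge n}\prod_{n\le i\le k}(1+a_i\bar y_i)^{-1}a_k\bar y_k=1,\qquad\prod_{i<n}(1-b_i\bar y_i)+\sum_{k<n}\prod_{k<i<n}(1-b_i\bar y_i)\,b_k\bar y_k=1.$$
By (6.2), a sequence of norm $D\le\sigma/2$ is mapped to one with
$$|U_n|\le\tfrac27D+C\sigma^2,\qquad|V_n|\le\max(|V_0|,\tfrac23D)+C\sigma^2,\qquad\|W_n\|\le\|W_0\|+C\sigma^2.$$
The same bounds hold for differences, with $C\sigma D$ in place of $C\sigma^2$. So the map is a $\frac34$-contraction of the ball, and the remaining claims follow from these bounds. ∎

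Let $\Delta_{\epsilon'}=U_0-g(\epsilon',V_0,W_0)$ and $\Delta=\Delta_\epsilon$. Let $\mathcal V$ be the set of real states with $|U_0|,|V_0|,\|W_0\|\le\sigma/100$.

Changing $\kappa$ at fixed $K$ changes only $x$, so it moves $U_0$ and $V_0$ by equal amounts. Hence $\bar y_0\,\partial_x\Delta_{\epsilon'}\in[\frac23,\frac43]$. In particular, starting from any state of $\mathcal V$, we can reach $\Delta_{\epsilon'}=0$ by adjusting $\kappa$ within the domain of $g$.

**Corollary 7.2.** *Let $\epsilon>0$ be small.*

*(a) The RG map has a real fixed point $\xi_*=(-y_*,y_*,0)+O(y_*^2)$. It attracts every orbit starting in $\mathcal V\cap\{\Delta=0\}$.*

*(b) This point is hyperbolic, with a single unstable eigenvalue $\lambda=1+\frac{\sqrt{17}-1}2y_*+O(y_*^2)$.*

*(c) Define $\Delta$ and $\mathcal V$ with the constant calibrator $y_*$. There is $\delta>0$ such that an orbit starting close enough to $\xi_*$, with $\Delta(\xi_0)\ne0$, stays in $\mathcal V$ up to the first time $N$ at which $|\Delta|\ge\delta$. The sign of $\Delta$ is preserved, and $\lambda^N|\Delta(\xi_0)|\asymp1$. The constants here depend on $\epsilon$.*

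*Proof.* (a) For the constant calibrator, the same contraction works on sequences indexed by $\mathbb Z$. Its unique fixed point is shift invariant, hence constant. The fixed point equations then give first $\|R\|=O(y_*^2)$, and next the stated location.

An orbit with $\Delta=0$ eventually lies in the $\sigma/2$-ball for the constant calibrator. Let $D$ be the upper limit of its distance to $\xi_*$. The bounds on differences give $D\le\frac34D$, so $D=0$.

(b) By Cauchy's estimate, the derivative at $\xi_*$ has $(x,y)$-block
$$1+y_*\begin{pmatrix}0&-4\\-1&-1\end{pmatrix}+O(y_*^2).$$
Its off-diagonal blocks are $O(y_*)$, and its $R$-block has norm at most $\frac13$. Take the Schur complement. The spectrum outside the disc of radius $\frac12$ consists of two eigenvalues $1+\frac{-1\pm\sqrt{17}}2y_*+O(y_*^2)$.

(c) By uniqueness in Theorem 7.1, $\{\Delta=0\}$ is the local stable manifold. Hence $\Delta(\xi')=\Delta(\xi)\big(\lambda+O(\|\xi-\xi_*\|)\big)$. In an adapted norm, the stable component $w$ of $\xi-\xi_*$ satisfies $\|w'\|\le\mu\|w\|+C|\Delta|$ with $\mu<1$.

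Up to time $N$, therefore, $|\Delta|$ grows geometrically, and $\sum_{n\le N}\|\xi_n-\xi_*\|\le C(\delta+\|\xi_0-\xi_*\|)$. This bounds the product of the corrections to $\lambda$. ∎

## 8. From the trajectory back to percolation

Let $S$ be the cluster of the origin for the short edges. Put $M(h)=\mathbb E[1-e^{-h|S|/\rho\ell}]$, and define $\bar M(h)$ likewise with $\mathcal C$ in place of $S$.

**Lemma 8.1.** *Let a model be represented by $(\kappa,K)$, with $\|K\|$ small, $\kappa\le2$ and $0\le\epsilon\le\frac15$. Then:*

*(a) $|M(20)/\rho-1|\le C(\|R\|+y^2)$.*

*(b) $\bar M(1)\le M(20)$. Consequently $\theta\le2\rho$, and $\chi\ge\rho^2\ell/40$.*

*(c) $\mathbb E|S\cap[-\ell/2,\ell/2]|\le C\rho^2\ell$.*

*(d) $y\ge-C(\|R\|+y^2)$.*

*Proof.* (a) Join each site of $[-N\ell,N\ell)$ to an extra ghost vertex with intensity $20/\rho\ell$. This is again an operator $e^{\mathcal D}$, with one end of each edge at the ghost. As $N\to\infty$, the weight of the event that a leg tested with $1_{[0,1)}$ is joined to the ghost tends to $M(20)/\rho$.

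The operator factorizes over the pieces of $Z[K]$. A wire block becomes *green*, meaning joined to the ghost, with weight $1-e^{-20}$. It stays plain with weight $e^{-20}$. A polymer has total variation at most $|K(X)|(41)\le e^{C|X|}\|K(X)\|$.

Group the terms according to the nearest green wire block on each side of $[0,1)$. Whatever lies beyond these two blocks cannot affect the event, so polymers there cancel by neutrality. The terms with $m$ polymers in between sum to at most $(C\|K\|)^m$. Terms with no green block on one side vanish as $N\to\infty$.

The term $m=0$ equals $1$. A single kink contributes nothing, because the leg reaches a green block with or without the cut. This proves (a).

(b) The long edges have total intensity at most $5/\rho^2\ell$ per site. Place ghost edges with intensity $1/\rho\ell$, and condition on $S$. The origin reaches the ghost either directly from $S$, or through a long edge whose other end reaches it off $S$. Jensen's inequality gives $\bar M(1)\le M(h)$ with $h=1+5\bar M(1)/\rho$.

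If $h>20$, concavity and (a) give $\bar M(1)\le2\rho h/20$. This implies $\bar M(1)\le\rho/5$, contradicting $h>20$. So $h\le20$. Finally, $\theta\le\bar M(1)$ and $M(20)\le20\chi/\rho\ell$.

(c) This follows from $Z[K](1_{[0,1)},1_{[0,1)})\le C$.

(d) Test four legs with the indicators of four consecutive blocks. The coefficient of the partition $\{12\,|\,34\}$ is nonnegative. It equals $\Phi(K)+O(\|R\|+y^2)$. ∎

**Lemma 8.2.** *There is $x_0>0$ such that for each $x_1\in(0,x_0]$ there is $\eta>0$ with the following property. If $\epsilon=0$, $x=x_1$ and $\|K\|\le\eta$, then $\theta\ge\rho/2$.*

*Proof.* While $x\in[x_1/2,2x_1]$, Theorem 5.1 shows that $|y|+\|R\|$ contracts by a factor $1-x_1/4$ at each step. Moreover $|x'-x|\le C(|y|+\|R\|)$. For small $\eta$, then, $x$ never leaves this interval, and $\rho_k$ has a limit of at least $\rho/2$. By Lemma 8.1(a), $M_k(20)$ has the same limit. Also $M_k(20)\le\bar M_k(20)\to\theta$. ∎

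We now fix $\sigma$ so small that all orbits in Theorem 7.1 satisfy the bound on $\|K\|$ required in Lemma 8.2 for $x_1=x_0$.

**Proposition 8.3.** *Fix $\epsilon>0$, a calibrator, and $\delta>0$. Let a model be represented by a state in $\mathcal V$.*

*(i) If $\Delta\ge\delta$, then $\theta\ge c\rho$.*

*(ii) If $\Delta\le-\delta$ and $\iota(n)\le C_0\,\kappa\rho^{-2}\ell^{-\epsilon}n^{-1-\alpha}$ for all $n$, then $\chi\le C\rho^2\ell$.*

*The constants depend on $\epsilon$, $\delta$ and $C_0$, but not on $\ell$ or $\rho$.*

*Proof.* If $|\epsilon'-\epsilon|$ is small in terms of $\delta$ and $\epsilon$, then $\Delta_{\epsilon'}$ has the sign of $\Delta$. Fix such an $\epsilon'$, smaller than $\epsilon$ in case (i) and larger in case (ii). Adjust $\kappa$ to the value $\tilde\kappa$ at which $\Delta_{\epsilon'}=0$.

Keep the short edges, and give the long edges the couplings $(\epsilon',\tilde\kappa)$. This auxiliary model is dominated by the given one in case (i), and dominates it in case (ii). Its orbit stays near the calibrator forever. Its normalizations therefore satisfy $\rho_k^2\asymp\rho^2L^{-k\epsilon'}$.

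(i) At scale $L^k\ell$ and with normalization $\rho_k$, the long edges of the given model have coupling of order $L^{k(\epsilon-\epsilon')}$. This exceeds $2$ for a bounded $k$. So the given model dominates a third one, which has the auxiliary short edges of step $k$ and long edges with $\epsilon=0$ and $x=x_0$. Lemma 8.2 gives $\theta\ge\rho_k/2$.

(ii) Put $t=\lfloor L^k\ell/4\rfloor$. The edges inside $[-2t,2t]$ are dominated by the auxiliary short edges of step $k$. By Lemma 8.1(c) and (2.1), some interval has
$$\Gamma\le Ct^{-1}\cdot\rho_k^2t\cdot\rho^{-2}\ell^{-\epsilon}t^\epsilon\le CL^{-k(\epsilon'-\epsilon)}.$$
This is below $\frac12$ for a bounded $k$. Then (F2) gives $\chi\le C\rho_k^2t$. ∎

## 9. The initial condition

In this section $\alpha=1$ and $\beta=\beta_1$, unless stated otherwise. Constants may depend on $j$. A *$t$-edge* is an edge of length at most $t$, and a *$t$-cluster* is a cluster for such edges.

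### 9.1 Local uniqueness

**Lemma 9.1.** *For each $a$, the probability that $\mathcal C$ is infinite while the $t$-cluster of $0$ stays in $[-at,at]$ tends to $0$ as $t\to\infty$.*

*Proof.* Given a $t$-cluster inside this interval, with probability at least $e^{-Ca}$ no longer edge touches it, and then it equals $\mathcal C$. So the $t$-cluster stays inside and has at least $n$ vertices with probability at most $e^{Ca}\mathbb P(n\le|\mathcal C|<\infty)$. If it has fewer than $n$ vertices, a longer edge touches it with probability at most $Cn/t$. Let $t\to\infty$ and then $n\to\infty$. ∎

The next estimate is the argument of Aizenman, Kesten and Newman [2], in the ghost form of [10].

**Lemma 9.2.** *Keep only the $t$-edges inside an interval $\Pi$. For $r\le t$ and $v>0$,*
$$\sum_{u,u'\in\Pi,\ 0<|u-u'|\le r}\frac{\mathbb P(u,u'\text{ lie in distinct clusters of size}\ge v)}{|u-u'|}\le C|\Pi|\sqrt{r/v}.$$

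*Proof.* We may assume $1\le v\le|\Pi|$. For $D\subset\Pi$ let $h(D)=\sum|e|\,(n_e-\iota(|e|))$. The sum is over pairs $e\subset\Pi$ of length at most $r$ that touch $D$, and $n_e$ is the number of edges on $e$. When a cluster is explored vertex by vertex, $h$ is a martingale whose increments have variance at most $Cr$.

Colour each vertex with probability $1-e^{-1/v}$, and let $D_*$ be the union of the clusters containing a coloured vertex. Exploring from the coloured vertices gives $\mathbb E|h(D_*)|\le C\sqrt{r|\Pi|}$. Let $D_u$ be the cluster of $u$. Doob's inequality on dyadic ranges of $|D_u|$ gives
$$\mathbb E\sum_{D\subset D_*}|h(D)|\le\sum_u\mathbb E\frac{|h(D_u)|}{\max(v,|D_u|)}\le C|\Pi|\sqrt{r/v}.$$
Now $h(D_*)-\sum_{D\subset D_*}h(D)$ is the sum of $|e|\,\iota(|e|)\ge c/|e|$ over the pairs joining two distinct coloured clusters. Two clusters of size at least $v$ are both coloured with probability at least $(1-e^{-1})^2$. ∎

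At scale $\ell$ we identify a block with its $\ell$ sites. Let $\Omega_B$ be the union of the $61$ blocks centred at $B$. Call $B$ *sound* if the short edges inside $\Omega_B$ have exactly one cluster of diameter at least $20\ell$, and its diameter is at least $40\ell$. This cluster is the *spine* of $B$. The spines of adjacent sound blocks intersect, because each contains a path of diameter at least $20\ell$ in the common part of the two windows.

**Lemma 9.3.** *Along some sequence $\ell\to\infty$, a block is sound with probability tending to $1$.*

*Proof.* **Step 1.** Keep the $t$-edges inside an interval $\Pi$ made of five parts of $d$ sites each. We allow $t=\infty$. Call a cluster *wide* if its diameter is at least $d$, and *crossing* if it meets the first and last parts. Let $N$ be the number of crossing clusters and $b=b(t,d)$ the expected number of wide ones. Let $z$ be uniform in the middle part, and let $E_z$ be the event that its cluster is wide. We claim that
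$$\mathbb E[(N-1)_+;E_z]\le C\,1_{t>d}+C\big((1+b)\min(t,d)/d\big)^{1/3}.\tag{9.1}$$

Each crossing cluster not containing $z$ has an edge passing over $z$. Edges longer than $d$ account for the first term. If any other such edge is removed, one of its ends $u$ is left in a wide cluster distinct from that of $z$. By Mecke's formula, these edges contribute at most
$$\frac Cd\sum_{z,u:\ 0<|u-z|\le\min(t,d)}\frac{\mathbb P(u,z\text{ lie in distinct wide clusters})}{|u-z|}.$$
The expected number of sites in wide clusters of size less than $v$ is at most $bv$. By Lemma 9.2, the distances in $(r/2,r]$ thus contribute at most $C\sqrt{r/v}+Cbv/d$. Optimizing $v$ and summing over dyadic $r$ gives (9.1).

**Step 2.** Write $b(d)=b(\infty,d)$. By Lemma 9.1, $\mathbb P(E_z)\ge\theta_1/2$ for large $d$. So (9.1) gives $\mathbb P(N\le n_0)\ge\theta_1/4$ with $n_0=C(1+b(d))^{1/3}$.

Let $\Lambda$ be a multiple of $20$. Split an interval of length $5\Lambda d$ into $20$ groups, each of $\Lambda/20$ consecutive translates of $\Pi$. A cluster of diameter at least $\Lambda d$ either has an edge longer than $d$, or crosses every translate in some group. By independence of the translates,
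$$b(\Lambda d)\le C\Lambda+20n_0+20(1-\theta_1/4)^{\Lambda/20-1}b(d).$$
For large $\Lambda$ the last coefficient is below $\frac12$. Hence $b(\Lambda^i)$ is bounded in $i$.

**Step 3.** Take $t=\Lambda^i$ and $d=\ell=at$, with $a$ a large integer. Split $\Pi$ into $a$ intervals of length $5t$. Each of these has a bounded expected number of crossing $t$-clusters. This follows from Step 2, since deleting an edge creates at most one new wide cluster. Every wide cluster of $\Pi$ crosses at least $a/10$ of the intervals. So $b(t,\ell)\le C$, uniformly in $a$.

By Lemma 9.1 and the ergodic theorem, with probability tending to $1$ the event $E_z$ holds for a fraction at least $\theta_1/2$ of the sites $z$. Therefore (9.1) gives
$$\limsup_{i\to\infty}\mathbb P(N\ge2)\le Ca^{-1/3}.$$

Next, let $p$ be the probability that no path of $t$-edges inside $\Omega_B$ joins its first block to its last. Place one translate of $\Omega_B$ on each side of the origin, at distance $\ell$ from it. If neither is crossed, the $t$-cluster of $0$ is confined. Approximate $\{|\mathcal C|=\infty\}$ within $\eta$ by a local event, which is independent of these translates for large $i$. Lemma 9.1 gives $p^2(\theta_1-\eta)\le\eta+o(1)$. So $p\to0$.

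Thus, outside an event of probability $Ca^{-1/3}+o(1)$, all paths of $t$-edges in $\Omega_B$ of diameter at least $6\ell$ belong to a single cluster $\Sigma$, and $\Sigma$ crosses $\Omega_B$.

**Step 4.** The expected number of other short edges in $\Omega_B$ is $O(a)$. By Mecke's formula and Lemma 9.1, with probability tending to $1$ each end $u$ of each such edge has one of two properties. Either its $t$-cluster leaves $[u-7\ell,u+7\ell]$, or its cluster has diameter at most $\ell$ once that edge is removed.

A cluster of diameter at least $20\ell$ contains a path of diameter at least $6\ell$ that stays $8\ell$ away from the ends of $\Omega_B$. If this path uses only $t$-edges, it lies in $\Sigma$. Otherwise it has a longer edge, whose ends cannot both have the second property, so one of them lies in $\Sigma$. Hence $B$ is sound. Let $i\to\infty$ and then $a\to\infty$. ∎

### 9.2 The first representation

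**Proposition 9.4.** *For every $\delta>0$ there are arbitrarily large $\ell$ with the following property. On a complex neighbourhood of $(\alpha,\beta)=(1,\beta_1)$ there is an analytic function $K$ with $\|K\|\le\delta$. For real parameters it represents the model at scale $\ell$, with $\rho=\theta_1$.*

*Proof.* Call a cluster of short edges *small* if its diameter is less than $20\ell$, and *large* otherwise. For a set $D$ of sites let $\mu_D=(\theta_1\ell)^{-1}\sum_{u\in D}\delta_{u/\ell}$. If $B$ is sound, its sites in large clusters are exactly its sites in the spine. Let $\mu_B$ be the measure of that set.

Call $B$ *good* if it is sound, $|\mu_B(f)-\int_Bf|\le\eta\|f\|$ for all $f$, and every small cluster meeting $B$ has at most $\eta\ell$ vertices. Otherwise call it *bad*. By Lemmas 9.1 and 9.3 and the ergodic theorem, we can choose $\ell$ so that a block is bad with probability at most $\eta$.

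A *bad interval* is a component of the set of blocks within distance $100$ of a bad block. For a bad interval $X$, define an activity $T(X)$ as follows. Its legs are summed over the sites of $X$ in large clusters, with weight $(\theta_1\ell)^{-1}$ each. Its terminals are the spines of the two end blocks. Connections are those made by short edges within $30$ blocks of $X$.

For fixed edges, the large clusters are described exactly by the series product of the $T(X)$ and of the wires $I[\mu_B]$ on the other blocks. Indeed, every connection in this product is real, because adjacent spines intersect. Conversely, consider an edge of a large cluster. Either it lies inside one bad interval, or both its ends lie in spines that are chained to the same stretch of wire.

A small cluster $D$ contributes a commuting factor $1+\delta_D$. Here $\delta_D$ puts two or more legs, tested with $\mu_D$, in a class of their own. Attach this factor to the block containing $\min D$.

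Write each resulting piece as $I(X)+F_X$, where $X$ is a bad interval or a single block outside the bad intervals. Put $F_X=0$ for all other polymers. Each $F_X$ is neutral. It lives on the $200$-block neighbourhood of $X$ and is determined by the edges there. With $\Sigma_X$ the sum of $\phi_B$ over the blocks within distance $21$ of $X$,
$$|F_X|(\phi)\le2e^{C\Sigma_X},\qquad|F_X|(\phi)\le C\eta\,e^{C\Sigma_X}\ \text{ if }|X|=1.$$
The second bound uses goodness and the fact that $\delta_D$ has at least two legs.

Expand the product, and group the polymers whose neighbourhoods overlap into unions $Y$. Distinct groups are independent. Taking expectations gives $Z=Z[K]$, where $K(Y)$ is the expected sum over groups with union $Y$.

There are at most $4^{|Y|}$ such groups. In each of them, either the number of single blocks or the total length of the bad intervals is at least $c|Y|$. Badness is finitely dependent, and a bad interval has a bad block in every $201$ consecutive blocks. Also $e^{C\sum\phi_B}\le e^{C'|Y|+c_1\sum\phi_B^2}$. Therefore
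$$\|K(Y)\|\le e^{C|Y|}\eta^{c|Y|}.$$

Changing $(\alpha,\beta)$ multiplies the law of the edges in $Y$ by an analytic density. Its $L^2$ norm is at most $e^{|Y|}$ on a neighbourhood that depends on $\ell$. By Cauchy–Schwarz the bound persists there, with $c$ halved. Take $\eta$ small. ∎

### 9.3 Reaching the approximate sequence

We need to know that kinks are not too rare. The recursion in the next proof is adapted from [3, 8].

**Lemma 9.5.** *If $\beta_1\theta_1^2=1$, then for every $\eta>0$ we have $\mathbb P(n\le|\mathcal C|<\infty)\ge n^{-\eta}$ for infinitely many $n$.*

*Proof.* Let $E(z,r)$ be the event that no path of $r$-edges joins $(-\infty,z-2r]$ to $[z+2r,\infty)$, and let $p(r)$ be its probability. It depends only on edges inside $(z-3r,z+3r)$.

Call an edge a *bridge* if its two ends continue, by disjoint paths, beyond distance $m$. By BK, a pair at large distance $n$ carries a bridge with probability at most $1-e^{-k/n^2}$. Here $k=\beta_1\mathbb P(\mathcal C\not\subset[-m,m])^2$, which tends to $1$ as $m\to\infty$.

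Let $r\ge m$ and $\Lambda$ be large, and consider the points $z\in6r\mathbb Z$ with $|z|\le\Lambda r/2$. The events $E(z,r)$ are independent. Use independent coins to thin them to probability $\bar p=\min(p(r),c_2\Lambda^{-1-k})$.

Suppose a thinned event occurs at $z$. Suppose also that, among the edges of length in $(r,\Lambda r]$, none has an end in $(z-2r,z+2r)$ and no bridge passes over $z$. Then $E(0,\Lambda r)$ occurs. By Harris's inequality this combination has probability at least $c\bar p\Lambda^{-k}$. For small $c_2$, Bonferroni's inequality gives
$$p(\Lambda r)\ge c\Lambda^{1-k}\bar p-\Lambda^2\bar p^2\ge\tfrac c2\Lambda^{1-k}\bar p.$$
Choosing $m$ and then $\Lambda$ large, we get $p(r)\ge r^{-\eta/10}$ along a geometric sequence of $r$.

Let $n=\lfloor r^{1/3}\rfloor$. With probability at least $\theta_1-Cn^2/r$, the $r$-edges inside $(-r,r)$ join $0$ to at least $n$ vertices. Independently, with probability at least $c\,p(r)^2$, both events $E(\pm4r,r)$ occur and no longer edge touches $[-6r,6r]$. Then $n\le|\mathcal C|<\infty$. ∎

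**Proposition 9.6.** *For every $\eta_1>0$ there are a starting scale and a step at which the orbit of the critical model with $\alpha=1$ satisfies*
$$0<y\le\eta_1,\qquad|x-y|\le\eta_1y,\qquad\|R\|\le Cy^2.$$

*Proof.* Suppose first that $\beta_1\theta_1^2>1$. Apply Proposition 9.4 at some $\beta<\beta_1$ close to $\beta_1$, and lower $\kappa$ until Lemma 8.2 applies. This gives percolation below $\beta_1$, which is absurd. By (F1) and (2.2), we therefore have $\kappa_k=(\rho_k/\theta_1)^2$.

Lemma 8.1(b) gives, for every $n$,
$$\theta_1\le M_k(20)\le\mathbb P(|\mathcal C|\ge n)+20n/\rho_k\ell_k.$$
So by Lemma 8.1(a), $|x_k|\le o(1)+C(\|R_k\|+y_k^2)$ while the orbit stays near $0$. Here $o(1)$ tends to $0$ as $\ell_k\to\infty$.

Fix $\eta\ll\eta_1$ and start at a large scale, with $|y|\le\eta$ and $\|R\|\le\eta^{3/2}$. These two bounds propagate. Indeed, they give $y'=y-y^2+O(\eta^{5/2})\le\eta$ and $\|R'\|\le\eta^{3/2}$, and Lemma 8.1(d) gives $y'\ge-\eta$.

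Suppose that $|y_k|\le\|R_k\|$ for all $k$. Then $\|K_k\|=O(2^{-k})$, so $M_k(20)=\theta_1+O(2^{-k})$. Now use $(1-e^{-n/\rho_k\ell_k})\,\mathbb P(|\mathcal C|\ge n)\le M_k(20)$ with $\ell_k\asymp\sqrt n$. We find that $\mathbb P(n\le|\mathcal C|<\infty)$ decays like a power of $n$, contradicting Lemma 9.5.

Hence $\|R\|<|y|$ at some step. By Theorem 5.1 this persists, with $|y'|\ge0.9|y|$ and $\|R'\|\le\frac13\|R\|+Cy^2$. Eventually, then, $\|R\|\le Cy^2$, and Lemma 8.1(d) forces $y>0$. From that point on, $w=x-y$ obeys
$$w'=(1+y)w+O\big(y(x^2+y^2)\big).$$
If $|w|>\eta_1y$ at all later steps, then $|w'|\ge(1+y/2)|w|$. Since $w$ is bounded, $\sum y_k<\infty$. But then $y_k\to0$ and $x_k\to0$, whereas $|w_k|$ is positive and increasing. This contradiction completes the proof. ∎

## 10. Proofs of the main theorems

**Proof of Theorem 1.1.** Take the step given by Proposition 9.6, with $\eta_1$ small in terms of $\sigma$. Start the calibrator at the corresponding value of $y$. The state at this step is continuous in $(\alpha,\beta)$, and $\beta_c\to\beta_1$. By Lemma 6.1, for small $\epsilon$ the state at $\beta=\beta_c$ lies in the interior of $\mathcal V$.

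If $\Delta>0$ there, Proposition 8.3(i) would give percolation slightly below $\beta_c$. If $\Delta<0$, part (ii) would give $\chi<\infty$ slightly above $\beta_c$. Hence $\Delta=0$, and **the critical orbit converges to $\xi_*$**.

Define $\nu=\log L/\log\lambda$. This does not depend on $j$. Since $y_*=s\sqrt{\epsilon/2}$, Corollary 7.2(b) gives the stated asymptotics.

Fix a step at which the critical orbit is well inside the neighbourhood of Corollary 7.2(c), and use the function $\Delta$ of that corollary. Consider a model whose state at this step is close to the critical one, with $\Delta\neq0$. At its exit time $N$ we have $\ell_N\asymp|\Delta|^{-\nu}$, and (2.2) gives $\rho_N\asymp\ell_N^{-\epsilon/2}$. Lemma 8.1(b) yields
$$\theta\le C|\Delta|^{\epsilon\nu/2},\qquad\chi\ge c|\Delta|^{-\alpha\nu}.\tag{10.1}$$
By Proposition 8.3, the first inequality can be reversed when $\Delta>0$, and the second when $\Delta<0$.

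For the model at $\beta$, analyticity gives $|\Delta|\le C|\beta-\beta_c|$. Then (10.1) is the upper bound on $\theta$ and the lower bound on $\chi$. These bounds are trivial if $\Delta=0$, since then $\rho_k\to0$ and $\rho_k^2\ell_k\to\infty$.

For the other two bounds, consider the hybrid model that has, at the fixed step, the short edges of parameter $\beta_c$ and the long edges of parameter $\beta$. Its state differs from the critical one only in $\kappa$. So its $\Delta$ has the sign of $\beta-\beta_c$ and is comparable to it. The hybrid is dominated by the true model for $\beta>\beta_c$, and dominates it for $\beta<\beta_c$. The reversed forms of (10.1) finish the proof. ∎

**Proof of Theorem 1.2.** Work at $\beta_c$. By (F3), the measures are locally bounded, uniformly in $\ell$, and their limit points are nonzero. It suffices to use Lipschitz test functions.

First take $\ell=\ell_k$, and count only connections by the short edges of step $k+m$. By (2.2), the result is
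$$\big(\kappa_{k+m}L^{m(1+\alpha)}\big)^{n/2}$$
times the one-class coefficient of $Z[K_{k+m}](\mathbf f(L^m\cdot))$. As $k\to\infty$ it converges, to a limit that depends only on $\xi_*$.

We now remove the cutoff. Apply (2.1) to the short edges of step $i$, with $t=a\ell_i$. By (F3) with $p=1$ it gives $\Gamma\le Ca^{-\epsilon}$. Taking $a$ large, (F2) gives $\mathbb E|S_i|\le C\ell_i^\alpha$.

By BK, two given sites are connected at step $i+1$ but not at step $i$ with probability at most
$$C\ell_i^{-1-\alpha}(\mathbb E|S_{i+1}|)^2\le C\ell_i^{-\epsilon}.$$
Sum over $i\ge k+m$, and use Cauchy–Schwarz and (F3) with $p=2n-3$ for the other $n-2$ points. The cutoff then changes the normalized sum by at most $CL^{-m\epsilon/2}$, uniformly in $k$. So the measures converge along $\ell_k$, to a limit independent of $j$.

Applying this to dilates of $\mathbf f$ shows that the normalized sum, as a function of $\log\ell$, is asymptotic to a continuous function of period $\log L$. The whole construction also works with $L+1$ in place of $L$, after decreasing $\epsilon_0$. The two periods are incommensurable, so that function is constant. This proves convergence as $\ell\to\infty$, from which homogeneity and translation invariance follow. ∎

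## 11. Suggestions for future work

**1)** Our value of $\epsilon_0$ is not explicit. One expects the fixed point to persist, and to remain hyperbolic, for all $\alpha\in(\frac13,1)$.

**2)** For $n=2$, homogeneity forces the limit in Theorem 1.2 to be a multiple of $|u-v|^{\alpha-1}\,du\,dv$. Möbius covariance for larger $n$ is not addressed here.

**3)** Giving each erased class a weight $q$ would define a similar map for the random-cluster model. Section 9 relies on independence and would need a substitute.

## References

[1] A. Abdesselam, A complete renormalization group trajectory between two fixed points, *Comm. Math. Phys.* 276 (2007).

[2] M. Aizenman, H. Kesten, C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, *Comm. Math. Phys.* 111 (1987).

[3] M. Aizenman, C. M. Newman, Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models, *Comm. Math. Phys.* 107 (1986).

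[4] P. W. Anderson, G. Yuval, D. R. Hamann, Exact results in the Kondo problem II, *Phys. Rev. B* 1 (1970).

[5] D. C. Brydges, P. K. Mitter, B. Scoppola, Critical $(\Phi^4)_{3,\epsilon}$, *Comm. Math. Phys.* 240 (2003).

[6] D. C. Brydges, H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, *Comm. Math. Phys.* 129 (1990).

[7] J. L. Cardy, One-dimensional models with $1/r^2$ interactions, *J. Phys. A* 14 (1981).

[8] H. Duminil-Copin, C. Garban, V. Tassion, Long-range models in 1D revisited, arXiv:2011.04642.

[9] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* 343 (2016).

[10] T. Hutchcroft, Locality of the critical probability for transitive graphs of exponential growth, *Ann. Probab.* 48 (2020).

[11] T. Hutchcroft, New critical exponent inequalities for percolation and the random cluster model, arXiv:1901.10363.

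[12] T. Hutchcroft, Sharp hierarchical upper bounds on the critical two-point function for long-range percolation on $\mathbb Z^d$, arXiv:2202.07634.

[13] T. Hutchcroft, Critical long-range percolation II: Low effective dimension, arXiv:2508.18808.

[14] M. C. Irwin, On the stable manifold theorem, *Bull. London Math. Soc.* 2 (1970).

[15] J. M. Kosterlitz, Phase transitions in long-range ferromagnetic chains, *Phys. Rev. Lett.* 37 (1976).

[16] Z. Li, K. Chen, Z. Fan, Y. Deng, The $6-\epsilon$ expansion for long-range Lee–Yang and percolation criticality, arXiv:2608.15120.

[17] C. M. Newman, L. S. Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$, *Comm. Math. Phys.* 104 (1986).

[18] G. Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, arXiv:1611.06169.
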